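\documentclass[11pt,a4paper,reqno]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[left=1.15in,right=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}

\title{A dimension-free width-volume inequality and the Weyl constants of the volume spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\vspace*{-2em}

\begin{abstract}
For every fixed $k\ge1$, the constant $a(n,k)$ in the Weyl law for the volume spectrum of $k$-dimensional cycles in $\R^n$ is shown to have order $n^{k/2}$. This follows from a non-asymptotic result: among Euclidean domains of given volume, the ball has the largest $p$-width up to a factor that depends on $k$, but neither on $p$ nor on the ambient dimension. In particular, the Gromov--Guth estimates for the $p$-widths of the unit ball and sphere hold with constants independent of $n$. The proof bends planes into a skeleton whose resolution increases as the dimension of the faces decreases.
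\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded, connected Lipschitz domain with volume $|\Omega|$, and let $1\le k<n$. The min-max volumes of $k$-dimensional mod $2$ cycles in $\Omega$ form a sequence $\omega_1^k(\Omega)\le\omega_2^k(\Omega)\le\cdots$ called the volume spectrum. Liokumovich, Marques and Neves~\cite{LMN} proved Gromov's conjectured Weyl law
\begin{equation}\label{E:Weyl}
\lim_{p\to\infty}p^{-\frac{n-k}{n}}\,\omega_p^k(\Omega)=a(n,k)\,|\Omega|^{\frac kn}
\end{equation}
under a topological condition on $\Omega$ that holds for convex domains. This paper determines how the constant $a(n,k)$ grows with $n$.

\begin{theorem}\label{main}
For every $k\ge1$ there are $c_k,C_k>0$ with the following properties. For all $n>k$, all bounded connected Lipschitz domains $\Omega\subset\R^n$ and all $p\ge1$,
\begin{equation}\label{main:ineq}
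\omega_p^k(\Omega)\le C_k\,n^{\frac k2}\,|\Omega|^{\frac kn}\,p^{\frac{n-k}{n}}.
\end{equation}
If $\Omega$ is a ball, the reverse inequality holds with $c_k$ in place of $C_k$. In particular,
\begin{equation}\label{main:Weyl}
c_k\,n^{\frac k2}\le a(n,k)\le C_k\,n^{\frac k2}.
\end{equation}
\end{theorem}

Upper bounds of the form~\eqref{main:ineq} with a constant depending on $n$ go back to L.~Guth's width-volume inequality~\cite{Gut07}, for $p=1$, and to the work of M.~Gromov~\cite{Gro03} and Guth~\cite{Gut09} on higher widths. The lower bound in Theorem~\ref{main} is obtained from their packing argument, see Section~\ref{S:Context}. What is new here is the upper bound of matching order, which to our knowledge was not known for any $k$, including the case of curves.

\medskip

The constants in the Weyl law for the Laplacian can be read off from the spectrum of a cube. Nothing similar is available for the volume spectrum, and the constants $a(n,k)$ were left undetermined in~\cite{LMN}. The only value we are aware of is $a(2,1)=\sqrt\pi$, due to O.~Chodosh and C.~Mantoulidis~\cite{CM}. In the absence of a formula, one may ask which mechanism governs their size. Theorem~\ref{main} shows that for cycles of fixed dimension it is ball packing: the cost of sweeping out $p$ disjoint balls accounts for the whole $p$-width of a ball, up to a factor that does not deteriorate with $n$.

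\medskip

The proof builds on Guth's method of bending and cancelling. One pushes most of each plane of a parallel family into a fixed $k$-dimensional skeleton, where different planes cancel modulo $2$, and has to bound the part that is left over. There are two new ingredients. The first is a skeleton that is coarse on the high-dimensional faces of the unit grid and increasingly fine on the low-dimensional ones, yet has volume only exponential in $n$ per unit cube. The second is a family of roundings, applied one after the other, each of which fails only on a few small cubes of each plane. The leftover parts then form a geometric series with sum $O(n^{k/2})$.

\medskip

The result has some limitations. It gives the order of $a(n,k)$ and not its value. The dependence of $C_k$ on $k$ is not optimized, so that nothing sharp is claimed when $k$ grows with $n$. Finally, our sweepouts are families of cycles, as in~\cite{Gut09,LMN}, whereas the inequality in~\cite{Gut07} is proved for the more restrictive families of fibers of a map.

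\medskip

Section~\ref{S:Prelims} fixes the notation and states the results that we quote. Section~\ref{S:Context} reviews the known approaches to the volume spectrum and derives the lower bound. Section~\ref{S:Rounding} introduces the skeleton and the roundings, and Section~\ref{S:Sweepouts} uses them to prove Theorem~\ref{main}. Section~\ref{S:Examples} gives dimension-free estimates for the entire volume spectrum of balls, spheres and cubes.

\section{Notations and preliminaries}\label{S:Prelims}

Throughout, $k\ge1$ is fixed, $n>k$ and $m=n-k$. Chains and cohomology have coefficients in $\Z_2$. We write $B^n$ for the unit ball, $\cH^k$ for Hausdorff measure and $|\cdot|_\infty$ for the maximum norm.

\subsection{Cycles and sweepouts}

Details on the following notions can be found in~\cite{Fed,Gut09,LMN}.

\begin{itemize}[leftmargin=1em]
\item \textbf{Cycles:} $\cZ_k(\Omega)$ is the group of flat $k$-cycles of $\Omega$ relative to its boundary, with the flat topology, and $\M$ is the mass in the open set $\Omega$. For the sphere we use absolute cycles. Restriction to a subdomain is continuous. Since multiplicities are taken modulo $2$, a rectifiable $k$-chain supported in a set $G$ has mass at most $\cH^k(G\cap\Omega)$.

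\item \textbf{Lipschitz chains:} The push-forward of a chain $E$ by a Lipschitz map $f$ is denoted by $f_\#E$. If $E$ is a finite union of boxes, the mass of $f_\#E$ is at most the integral over $E$ of the Jacobian of $f$. For $E$ with bounded mass and boundary mass and $f$ with bounded Lipschitz constant, $f_\#E$ depends continuously, in the flat topology, on $E$ (in mass) and on $f$ (in the uniform norm).

\item \textbf{Fundamental class:} By Almgren's theorem~\cite{Alm62}, if $\Omega$ is convex or a sphere, then $\cZ_k(\Omega)$ is a $K(\Z_2,m)$. We call $\lambda$ the generator of $H^m(\cZ_k(\Omega))$. If $\Omega$ is convex and $V$ is a $k$-dimensional subspace, the family of parallel planes
\[
S^m=V^\perp\cup\{\infty\}\ni y\longmapsto (V+y)\cap\Omega
\]
pulls $\lambda$ back to a nonzero class. For a general connected domain, $\lambda$ is defined as the pull-back of the class of a ball contained in $\Omega$ under the restriction map. The two definitions agree for convex domains.

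\item \textbf{Widths:} A $p$-sweepout is a continuous map $F\colon X\to\cZ_k(\Omega)$, defined on a finite complex, such that $F^*\lambda^p\ne0$ and the mass of $F(x)$ in balls of radius $r$ tends to $0$ with $r$, uniformly. The $p$-width is
\[
\omega_p^k(\Omega)=\inf_F\,\sup_{x\in X}\M(F(x)).
\]
The families constructed below are supported on semialgebraic sets of dimension $k$ whose complexity is bounded within each family. By Crofton's formula they satisfy the condition on small balls, and we will not mention it again.

\item \textbf{Packing inequality:} (see~\cite{Gro03,Gut09,LMN}). If $B_1,\dots,B_p$ are disjoint open balls in a convex domain $\Omega$, then
\begin{equation}\label{E:packing}
\omega_p^k(\Omega)\ge\omega_1^k(B_1)+\dots+\omega_1^k(B_p).
\end{equation}

\item \textbf{Width of the sphere:} (Almgren~\cite{Alm65}, see also~\cite{Gut14}). For all $n>k$,
\begin{equation}\label{E:Almgren}
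\omega_1^k(S^n)=\cH^k(S^k).
\end{equation}
\end{itemize}

\subsection{Elementary estimates}

\begin{itemize}[leftmargin=1em]
\item \textbf{Volume of the ball:} Since $\Gamma(1+n/2)\ge(n/2e)^{n/2}$,
\begin{equation}\label{E:ball}
|B^n|^{1/n}\le\sqrt{2\pi e/n}.
\end{equation}

\item \textbf{Uniform law of large numbers:} Let $\theta,\theta_1,\dots,\theta_n$ be independent and uniformly distributed in $[0,1]^k$. The slabs of $\R^k$ form a Vapnik--Chervonenkis class. Hence, by~\cite{VC}, with probability tending to $1$ as $n\to\infty$,
\begin{equation}\label{E:VC}
\#\{i:\theta_i\cdot v\in I\}\le n\,\mathbb P(\theta\cdot v\in I)+n^{2/3}
\quad\text{for all $v\in\R^k$ and all intervals $I$.}
\end{equation}
\end{itemize}

We also need a bound on Jacobians that does not involve Lipschitz constants.

\begin{lemma}\label{L:monotone}
Let $Q\subset\R^r$ be a box and let $f\colon Q\to\R^n$ have coordinates $f_i=\beta_i\circ\ell_i$, with $\ell_i$ affine and $\beta_i$ nondecreasing and Lipschitz. If each $f_i$ has oscillation at most $\tau$ on $Q$, then the $r$-dimensional Jacobian of $f$ has integral at most $(n\tau)^r$.
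\end{lemma}

\begin{proof}
The Jacobian is at most the sum of the absolute values of the $r\times r$ minors of $Df$, and there are at most $n^r$ of them. Consider the minor with rows in $I$. It vanishes unless $(\ell_i)_{i\in I}$ is invertible. In that case we take these functions as coordinates, and the integral of the minor is at most $\prod_{i\in I}\int_{\ell_i(Q)}\beta_i'\le\tau^r$.
\end{proof}

\section{The volume spectrum of Euclidean domains}\label{S:Context}

This section recalls the three known aspects of the theory on which Theorem~\ref{main} rests. The two statements proved here are essentially known, and we include proofs in the form that we need.

\subsection{Weyl law}

The volume spectrum was introduced by Gromov~\cite{Gro88,Gro03} as a nonlinear counterpart of the Laplace spectrum. The growth rate $p^{(n-k)/n}$ was established in~\cite{Gro03,Gut09} and the limit~\eqref{E:Weyl} in~\cite{LMN}. On compact Riemannian manifolds, the Weyl law was proved for hypersurfaces in~\cite{LMN}, for curves in dimension three by Guth and Liokumovich~\cite{GL}, and for curves in all dimensions by B.~Staffa~\cite{Sta}. The constant is the same as in the Euclidean case, so the estimate $a(n,1)\asymp\sqrt n$ in~\eqref{main:Weyl} applies to the $1$-cycles of every such manifold.

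\subsection{Lower bounds by packing}

Stereographic projection maps $B^n$ onto a hemisphere with conformal factor between $1$ and $2$. A relative cycle in the hemisphere, together with its mirror image, is a cycle in $S^n$. This doubling preserves $\lambda$, and so does restriction to the hemisphere. Therefore
\begin{equation}\label{E:doubling}
\omega_p^k(B^n)\le\omega_p^k(S^n)\le2^{k+1}\omega_p^k(B^n).
\end{equation}
By~\eqref{E:Almgren}, a ball of radius $\rho$ thus has $1$-width at least $\gamma_k\rho^k$, where $\gamma_k=2^{-k-1}\cH^k(S^k)$.

\begin{proposition}\label{P:lower}
For all $n>k$ and $p\ge1$, we have $\omega_p^k(B^n)\ge4^{-k}\gamma_k\,p^{(n-k)/n}$.
\end{proposition}

\begin{proof}
Let $\rho=p^{-1/n}/4$. By comparison of volumes, a maximal $2\rho$-separated subset of $\frac12B^n$ has at least $(4\rho)^{-n}=p$ points. The open balls of radius $\rho$ about these points are disjoint and lie in $B^n$, and~\eqref{E:packing} applies.
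\end{proof}

\subsection{Upper bounds by cancellation}

Following~\cite{Gut09}, a $p$-sweepout can be assembled from $p$ copies of a $1$-sweepout. The topological fact behind this goes back to Nakaoka's work on symmetric products~\cite{Nak}.

\begin{lemma}\label{L:sums}
Let $B$ be a ball and let $T\colon S^m=\R^m\cup\{\infty\}\to\cZ_k(B)$ be continuous, with $T(\infty)=0$ and $T^*\lambda\ne0$. For every $p$ there are a finite complex $X$ and a continuous map $F\colon X\to\cZ_k(B)$ such that $F^*\lambda^p\neq0$ and every value of $F$ is a sum of at most $p$ values of $T$.
\end{lemma}

\begin{proof}
If $m=1$, let $X=\R P^p$ be the projective space of real polynomials of degree at most $p$, and let $F$ be the sum of $T$ over the real roots, with multiplicity. This map is continuous because colliding roots cancel and $T(\infty)=0$. It restricts to $T$ on the polynomials of degree at most one, so $F^*\lambda$ generates the cohomology ring of $X$.

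If $m\ge2$, let $X=(S^m)^p/\mathfrak S_p$ and $F(y_1,\dots,y_p)=T(y_1)+\dots+T(y_p)$. Choose distinct points $z_1,\dots,z_p\in S^m$, and let $\zeta\in X$ be the configuration that they form. The open set $X_i$ of configurations avoiding $z_i$ is contractible, so $F^*\lambda$ lifts to a class $\alpha_i\in H^m(X,X_i)$. Let the $i$-th point of $\zeta$ vary over $S^m$ while the others stay fixed. On this sphere $F$ is a translate of $T$, hence $\alpha_i$ restricts to the generator of $H^m(S^m,S^m\setminus\{z_i\})$. Near $\zeta$ the space $X$ is a product of $p$ discs, and it follows that
\[
\alpha_1\cdots\alpha_p\ \text{ generates }\ H^{mp}\Big(X,\bigcup_iX_i\Big)=H^{mp}(X,X\setminus\{\zeta\}).
\]
Away from the configurations with a repeated point, which have codimension $m\ge2$, the polyhedron $X$ is a manifold. It therefore carries a fundamental class modulo $2$, on which $F^*\lambda^p$ takes the value $1$.
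\end{proof}

Suppose now that every $T(y)$ is the sum of a chain supported in a fixed $k$-dimensional set $G$ and a remainder of mass at most $R$. Then every value of $F$ has mass at most $\cH^k(G\cap B)+pR$. This is Guth's cancellation principle. In~\cite{Gut07,Gut09}, $G$ is the $k$-skeleton of a cubical lattice and $T$ is obtained by bending parallel planes, in the manner of the Federer--Fleming deformation.

In high dimension the two terms play different roles. A bound $A^n$ for the volume of $G$ per unit cube is harmless, because it is absorbed by a dilation of ratio $A$. The remainder, on the other hand, has to be of order $n^{k/2}$. The difficulty is already visible for $k=1$. A line has $n-1$ free parameters, so it can be caught on about $n/2$ different squares of the unit grid at once, and each of them contributes a length of order one. We will therefore subdivide the low-dimensional faces, and do so more finely as their dimension decreases.

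\section{Rounding at several scales}\label{S:Rounding}

The construction has levels $j=0,1,\dots,J+1$. For $j\ge1$ put
\[
\eta_j=4^{-j-3},\qquad N_j=4\eta_j^{-k},\qquad d_j=2^{-j}n\qquad(1\le j\le J),
\]
and at the last level put
\[
N_{J+1}=n^{3k},\qquad d_{J+1}=k.
\]
Two more parameters, $\eta_0$ and $\eta_{J+1}$, will be chosen very small in Section~\ref{S:direction}. Let $\varepsilon_j=(N_1\cdots N_j)^{-1}$ and $\pi_j=\eta_1\cdots\eta_j$, with $\varepsilon_0=\pi_0=1$. Then
\begin{equation}\label{E:eps}
\varepsilon_j=4^{-j}\pi_j^k\quad(j\le J),\qquad \varepsilon_{J+1}\le n^{-3k}.
\end{equation}

We take $J=\lceil\log_2\log_2n\rceil$ if $n\ge n_0$, and $J=0$ if $n<n_0$. Here $n_0=n_0(k)$ is so large that, for $n\ge n_0$, the event~\eqref{E:VC} has positive probability and
\begin{equation}\label{E:n0}
k+\Big(\frac{4}{\varepsilon_J\pi_J}+2\Big)n^{2/3}\le\frac{4^{-J}n}{8}.
\end{equation}
Such an $n_0$ exists because $\log\frac{1}{\varepsilon_J\pi_J}=O_k(J^2)=o(\log n)$.

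\subsection{The skeleton}

Let $G$ be the set of points $z\in\R^n$ such that
\begin{equation}\label{E:G}
\#\{i:z_i\notin\varepsilon_j\Z\}\le d_j\qquad\text{for all }1\le j\le J+1.
\end{equation}
It is a closed, $\Z^n$-periodic union of faces of dimension at most $k$ of the cubical grid of mesh $\varepsilon_{J+1}$.

\begin{lemma}\label{L:G}
There is a constant $A$, depending only on $k$, such that $\cH^k(G\cap[0,1]^n)\le A^n$.
\end{lemma}

\begin{proof}
It is enough to count the open faces of $G$ in $[0,1]^n$. On such a face the sets $S_j=\{i:z_i\notin\varepsilon_j\Z\}$ are constant, and $S_1\supset\dots\supset S_{J+1}$ with $|S_j|\le d_j$. The number of these chains of sets is at most $2^{n+d_1+\dots+d_J}\le4^n$.

Fix the chain. A coordinate outside $S_1$ takes at most $N_1+1$ values. A coordinate in $S_j\setminus S_{j+1}$ takes at most $N_1\cdots N_{j+1}$ values. A coordinate in $S_{J+1}$ ranges over one of $N_1\cdots N_{J+1}$ intervals. Hence the number of faces is at most
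\[
4^n(2N_1)^n\prod_{j=1}^JN_{j+1}^{d_j}.
\]
For $n<n_0$ this is bounded in terms of $k$. For $n\ge n_0$, the number $N_1$ depends only on $k$, and
\[
\frac1n\sum_{j=1}^Jd_j\log_2N_{j+1}\le\sum_{j\ge1}2^{-j}\big(2+2k(j+4)\big)+2^{-J}\,3k\log_2n .
\]
The series converges and the last term is at most $3k$.
\end{proof}

\subsection{Staircase functions}

For $0<\eta<1$, let $\psi_\eta\colon\R\to\R$ be the continuous function that equals $l$ on $[l-\frac{1-\eta}2,l+\frac{1-\eta}2]$ for every $l\in\Z$ and is affine between these intervals. Define
\[
\varphi_0=\psi_{\eta_0},\qquad\varphi_j=\varepsilon_j\,\psi_{\eta_j}(\varphi_{j-1}/\varepsilon_j)\quad(1\le j\le J+1).
\]
Each $\varphi_j$ is nondecreasing, fixes the integers and satisfies $\varphi_j(x+1)=\varphi_j(x)+1$. Moreover,
\begin{equation}\label{E:displacement}
|\varphi_j(x)-x|\le1,\qquad|\varphi_j(x)-\varphi_{j-1}(x)|\le\varepsilon_j/2.
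\end{equation}
The function $\varphi_j$ has slope $\sigma_j=(\eta_0\pi_j)^{-1}$ on a union $W_j$ of disjoint open intervals, which we call the windows of level $j$. It maps each of them onto an interval between consecutive points of $\varepsilon_j\Z$. The sets $W_j$ decrease with $j$, and
\begin{equation}\label{E:frozen}
x\notin W_j\quad\Longrightarrow\quad\varphi_{J+1}(x)=\varphi_j(x)\in\varepsilon_j\Z.
\end{equation}

Put $h_0=1$ and $h_j=\varepsilon_j/\sigma_{j-1}$ for $j\ge1$. The windows of level $j$ have length $\eta_jh_j$. Each window of level $j-1$ contains $N_j$ of them, with centers spaced by $h_j$. We will take $1/\eta_0$ to be an integer. Then all ratios $h_{j-1}/h_j$ are integers, and by induction the centers of the windows of level $j$ are congruent modulo $h_j$.

Let $W_j^+$ be obtained by doubling each window of level $j$ about its center. Then $W_j^+\subset W_0^+$, and therefore
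\begin{equation}\label{E:difference}
x,x'\in W_j^+\quad\Longrightarrow\quad
\operatorname{dist}(x-x',h_j\Z)<2\eta_jh_j\ \text{ and }\ \operatorname{dist}(x-x',\Z)<2\eta_0.
\end{equation}

\subsection{Choice of the planes}\label{S:direction}

We choose $\theta_1,\dots,\theta_n\in[0,1]^k$ with algebraically independent coordinates, and satisfying~\eqref{E:VC} if $n\ge n_0$. This is possible because algebraic independence holds almost surely. Let $\Theta$ be the $n\times k$ matrix with rows $\theta_i$, and let $V$ be its image. The plane $V+y$, for $y\in V^\perp\cong\R^m$, is parametrized by
\[
x_y(u)=\Theta u+y,\qquad u\in\R^k.
\]
The map $x_y$ is $\sqrt{kn}$-Lipschitz.

Fix a ball $B\subset\R^n$ centered at the origin, and an integer $U$ such that $\operatorname{dist}(x_y(u),B)>\sqrt n$ whenever $y\in V^\perp$ and $|u|_\infty\ge U$. Only the parameters $u$ in $D=[-U,U]^k$ will matter.

\begin{lemma}\label{L:generic}
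For every $h>0$ there is $\eta(h)\in(0,1/4)$ with the following property. Let $\eta\le\eta(h)$ and $|v|_\infty\le2U$, and suppose that $\operatorname{dist}(\theta_i\cdot v,h\Z)<2\eta h$ for all $i$ in a set $I$ of $k+1$ indices. Then $|\theta_i\cdot v|<2\eta h$ for all $i\in I$, and $|v|_\infty<h$.
\end{lemma}

\begin{proof}
There is a relation $\sum_{i\in I}c_i\theta_i=0$ whose coefficients are, up to sign, the $k\times k$ minors of $(\theta_i)_{i\in I}$. By algebraic independence, the $c_i$ are linearly independent over $\mathbb Q$. If $l_i$ is the integer nearest to $\theta_i\cdot v/h$, then
\[
|l_i|\le\frac{2kU}h+1,\qquad\Big|\sum_{i\in I}c_il_i\Big|\le2\eta\sum_{i\in I}|c_i|.
\]
There are finitely many possible sets $I$ and vectors $(l_i)$, so for small $\eta$ all $l_i$ vanish. Since the $\theta_i$, $i\in I$, span $\R^k$, the bound $|v|_\infty<h$ follows after decreasing $\eta$.
\end{proof}

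We now fix $\eta_0\le\min\{\eta(1),1/k\}$ with $1/\eta_0$ an integer. This determines $h_1,\dots,h_{J+1}$. We then fix $\eta_{J+1}\le\eta(h_{J+1})$. These two parameters depend on $n$ and $B$, but they will not appear in the final estimates.

For $y\in V^\perp$ and $u\in D$, consider the set of indices
\[
I_j(y,u)=\{i:\theta_i\cdot u+y_i\in W_j^+\}.
\]
The next lemma says that two distant points of the same plane have few indices in common. It holds uniformly in $y$ because $y$ cancels in differences.

\begin{lemma}\label{L:overlap}
Let $1\le j\le J$ and let $u,u'\in D$ satisfy $|u-u'|_\infty\ge h_j$. Then, for every $y$,
\[
|I_j(y,u)\cap I_j(y,u')|\le\frac{4^{-j}n}4.
\]
\end{lemma}

\begin{proof}
Let $v=u-u'$. For an index $i$ in the intersection, $\theta_i\cdot v$ satisfies both conclusions of~\eqref{E:difference}. By Lemma~\ref{L:generic} with $h=1$, at most $k$ of the numbers $\theta_i\cdot v$ are within $2\eta_0$ of a nonzero integer. The others lie in
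\[
Y=(-2\eta_0,2\eta_0)\cap\big(h_j\Z+(-2\eta_jh_j,2\eta_jh_j)\big).
\]
This set is a union of at most $4\eta_0/h_j+2$ disjoint intervals, and $\eta_0/h_j=(\varepsilon_j\pi_{j-1})^{-1}\le(\varepsilon_J\pi_J)^{-1}$.

Let $\theta$ be uniform in $[0,1]^k$, and condition on all its coordinates except one at which $|v|_\infty$ is attained. Then $\theta\cdot v$ is uniform on an interval of length $|v|_\infty\ge h_j$, which is covered by at most $2|v|_\infty/h_j$ intervals of length $h_j$. Each of the latter meets $Y$ in measure at most $4\eta_jh_j$. Hence
\[
\mathbb P(\theta\cdot v\in Y)\le8\eta_j=4^{-j}/8.
\]
Applying~\eqref{E:VC} to each interval of $Y$, we find that the intersection has at most
\[
k+\frac{4^{-j}n}8+\Big(\frac4{\varepsilon_J\pi_J}+2\Big)n^{2/3}
\]
elements, and~\eqref{E:n0} gives the claim.
\end{proof}

\subsection{Exceptional cubes}

For $1\le j\le J+1$, divide $D$ into closed cubes of side $h_j$. Such a cube $Q$ is called \emph{exceptional} for $y$ if $|I_j(y,u)|>d_j$ for some $u\in Q$.

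\begin{proposition}\label{P:few}
For every $y\in V^\perp$, the number of exceptional cubes of level $j$ is at most $2^{k+j+1}$ if $1\le j\le J$, and at most $3^kn^{k+1}$ if $j=J+1$.
\end{proposition}

\begin{proof}
Let $j\le J$. Split the cubes into $2^k$ classes according to the parities of their positions. Points in different cubes of one class are at distance at least $h_j$ in the maximum norm. If a class contained $2^{j+1}$ exceptional cubes, Lemma~\ref{L:overlap} would give $2^{j+1}$ subsets of $\{1,\dots,n\}$, each of size greater than $2^{-j}n$, with pairwise intersections of size at most $4^{-j}n/4$. By Bonferroni's inequality their union would have more than
\[
2n-\frac{4^{j+1}}2\cdot\frac{4^{-j}n}4=\frac{3n}2
\]
elements, which is impossible.

Let $j=J+1$ and fix a set $I$ of $k+1$ indices. By~\eqref{E:difference} and Lemma~\ref{L:generic}, any two points $u\in D$ with $I\subset I_{J+1}(y,u)$ are at distance less than $h_{J+1}$ in the maximum norm. These points therefore meet at most $3^k$ cubes. There are at most $n^{k+1}$ choices of $I$.
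\end{proof}

\section{Construction of the sweepouts}\label{S:Sweepouts}

We keep the notation of Section~\ref{S:Rounding}. The aim of this section is the following statement, from which Theorem~\ref{main} will follow by cancellation and scaling.

\begin{proposition}\label{P:key}
There is a constant $K$, depending only on $k$, with the following property. For every ball $B\subset\R^n$ centered at the origin there is a continuous map $T\colon S^m\to\cZ_k(B)$ with $T(\infty)=0$ and $T^*\lambda\ne0$, such that
\[
T(y)=T'(y)+T''(y),\qquad\operatorname{spt}T'(y)\subset G,\qquad\M(T''(y))\le Kn^{k/2}.
\]
\end{proposition}

The idea is to round each point of the plane with $\varphi_1,\varphi_2,\dots$ in turn, and to stop when it lies in an exceptional cube. Points that are never stopped end up in $G$. The pieces that stop at different levels are joined by straight-line homotopies.

\subsection{A continuous stopping rule}

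Being exceptional is not a continuous condition on $y$, so we let each cube stop gradually. Choose a continuous function $\chi_j\colon\R\to[0,1]$ that equals $1$ on $W_j$ and vanishes outside $W_j^+$. For a cube $Q$ of level $j$, put
\[
b_Q(y)=\min\Big\{1,\Big(\max_{u\in Q}\sum_{i=1}^n\chi_j(\theta_i\cdot u+y_i)-\lfloor d_j\rfloor\Big)_+\Big\}.
\]
This is a continuous function of $y$ with the following two properties.
\begin{enumerate}[label=(\alph*)]
\item If $b_Q(y)>0$, then $Q$ is exceptional for $y$.
\item If $b_Q(y)<1$, then for every $u\in Q$ at most $d_j$ coordinates of $x_y(u)$ lie in $W_j$.
\end{enumerate}
For each $Q$ with $b_Q(y)>0$, take the concentric closed cube of side $b_Q(y)h_j$, and let $H_j(y)$ be the union of these cubes. Define
\[
E_0=D,\qquad E_j=E_j(y)=D\setminus\big(H_1(y)\cup\dots\cup H_j(y)\big).
\]
The sets $E_j$ are finite unions of boxes. They have uniformly bounded perimeter and depend continuously on $y$ in measure.

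Let $\Phi_j\colon\R^n\to\R^n$ apply $\varphi_j$ to every coordinate, and set
\[
f_j=\Phi_j\circ x_y,\qquad g_j(u,s)=(1-s)f_j(u)+sf_{j+1}(u),\quad s\in[0,1].
\]
We define $T(y)$ as the restriction to $B$ of
\begin{equation}\label{E:T}
(f_1)_\#D+\sum_{j=1}^J\partial\,(g_j)_\#\big(E_j\times[0,1]\big).
\end{equation}

\begin{lemma}\label{L:topology}
The map $T$ extends continuously to $S^m$ with $T(\infty)=0$, and $T^*\lambda\ne0$.
\end{lemma}

\begin{proof}
By~\eqref{E:displacement}, the points $f_j(u)$ and $g_j(u,s)$ are within $\sqrt n$ of $x_y(u)$. They are thus outside $B$ when $u\in\partial D$, and for all $u$ when $|y|$ is large. So $T(y)$ is a relative cycle, and it vanishes for large $|y|$. It is continuous in $y$ because $E_j$, $f_j$ and $g_j$ are.

Replace $[0,1]$ in~\eqref{E:T} by $[0,t]$ and let $t$ decrease to $0$. This deforms $T$ to the family $(f_1)_\#D$. The straight-line homotopy from $\Phi_1$ to the identity then deforms it to the family $(V+y)\cap B$. During both deformations, the cycles vanish for $y$ outside a fixed compact set. Hence $T$ is homotopic to the family of parallel planes, on which $\lambda$ is nonzero.
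\end{proof}

\subsection{Mass of the remainder}

The $j$-th boundary in~\eqref{E:T} equals
\[
(f_j)_\#E_j+(f_{j+1})_\#E_j+(g_j)_\#(\partial E_j\times[0,1]).
\]
Since the $E_j$ are nested, $T(y)$ is the restriction to $B$ of $T'(y)+T''(y)$, where
\begin{align}
T'(y)&=(f_{J+1})_\#E_{J+1},\notag\\
T''(y)&=\sum_{j=1}^{J+1}(f_j)_\#(E_{j-1}\setminus E_j)+\sum_{j=1}^J(g_j)_\#(\partial E_j\times[0,1]).\label{E:remainder}
\end{align}
We estimate the two sums separately. In each of them the last term needs its own argument, because $\sigma_{J+1}$ is not controlled.

\begin{lemma}\label{L:stopped}
The first sum in~\eqref{E:remainder} has mass at most $2^{k+1}(kn)^{k/2}+(3k+3)^k$.
\end{lemma}

\begin{proof}
By (a), the set $E_{j-1}\setminus E_j\subset H_j(y)$ is covered by the exceptional cubes of level $j$. For $j\le J$, the map $f_j$ is $\sigma_j\sqrt{kn}$-Lipschitz, and $h_j\sigma_j=\varepsilon_j/\eta_j\le4^{-j}$ by~\eqref{E:eps}. In view of Proposition~\ref{P:few}, these levels contribute at most
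\[
\sum_{j=1}^J2^{k+j+1}\big(4^{-j}\sqrt{kn}\big)^k\le2^{k+1}(kn)^{k/2}.
\]

On a cube of level $J+1$, each coordinate of $x_y$ oscillates by at most $kh_{J+1}$. Each coordinate of $f_J$ therefore oscillates by at most $kh_{J+1}\sigma_J=k\varepsilon_{J+1}$, and by~\eqref{E:displacement} each coordinate of $f_{J+1}$ by at most $(k+1)\varepsilon_{J+1}$. Lemma~\ref{L:monotone} and Proposition~\ref{P:few} bound the contribution of the last level by
\[
3^kn^{k+1}\big(n(k+1)\varepsilon_{J+1}\big)^k\le(3k+3)^k\,n^{2k+1-3k^2}\le(3k+3)^k.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:bridges}
The second sum in~\eqref{E:remainder} has mass in $B$ at most $k2^{k+1}(kn)^{k/2}+k2^{k+4}$.
\end{lemma}

\begin{proof}
We may assume that $J\ge1$. The image of $\partial D\times[0,1]$ lies outside $B$. The rest of $\partial E_j$ is contained in the facets of the cubes that form $H_1(y),\dots,H_j(y)$. These facets have side at most $h_1\le\eta_0$, and by Proposition~\ref{P:few} their number is at most
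\[
2k\sum_{i=1}^j2^{k+i+1}\le k2^{k+j+3}.
\]
Let $\Sigma$ be one of them. By~\eqref{E:displacement} we have $|\partial_sg_j|\le\varepsilon_{j+1}\sqrt n$. The integral of the Jacobian of $g_j$ over $\Sigma\times[0,1]$ is thus at most $\varepsilon_{j+1}\sqrt n$ times the supremum over $s$ of the integral over $\Sigma$ of the $(k-1)$-dimensional Jacobian of $g_j(\cdot,s)$.

If $j<J$, then $g_j(\cdot,s)$ is $\sigma_{j+1}\sqrt{kn}$-Lipschitz and $\eta_0\sigma_{j+1}=1/\pi_{j+1}$. By~\eqref{E:eps}, the facet $\Sigma$ contributes at most
\[
\varepsilon_{j+1}\sqrt n\,\Big(\frac{\sqrt{kn}}{\pi_{j+1}}\Big)^{k-1}\le4^{-j-1}(kn)^{k/2}.
\]
Summing over the facets and over $j<J$ gives at most $k2^{k+1}(kn)^{k/2}$.

If $j=J$, the coordinates of $g_J(\cdot,s)$ are obtained from those of $x_y$ by applying the nondecreasing function $(1-s)\varphi_J+s\varphi_{J+1}$, which commutes with integer translations. The coordinates of $x_y$ oscillate by at most $k\eta_0\le1$ on $\Sigma$, so those of $g_J(\cdot,s)$ oscillate by at most $1$. By Lemma~\ref{L:monotone}, the facet contributes at most $\varepsilon_{J+1}\sqrt n\,n^{k-1}\le n^{-2k}$. As $2^J\le2\log_2n$, the total for $j=J$ is at most $k2^{k+4}n^{-2k}\log_2n\le k2^{k+4}$.
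\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:key}]
The topological assertions are Lemma~\ref{L:topology}, and the bound on $T''(y)$ follows from Lemmas~\ref{L:stopped} and~\ref{L:bridges}. It remains to locate $T'(y)$. Let $u\in E_{J+1}$ and $1\le j\le J+1$. Since $u\notin H_j(y)$, any cube $Q$ of level $j$ that contains $u$ has $b_Q(y)<1$. By (b), at most $d_j$ coordinates of $x_y(u)$ lie in $W_j$. By~\eqref{E:frozen}, at most $d_j$ coordinates of $f_{J+1}(u)$ lie outside $\varepsilon_j\Z$. Hence $f_{J+1}(u)$ satisfies~\eqref{E:G}. As $G$ is closed, it contains the support of $T'(y)$.
\end{proof}

We can now conclude, using the averaging over translations from~\cite{Gut07}.

\begin{proof}[Proof of Theorem~\ref{main}]
Both sides of~\eqref{main:ineq} scale in the same way, so we may dilate $\Omega$ until $A^n|\Omega|=p$. By periodicity, Fubini's theorem and Lemma~\ref{L:G},
\[
\int_{[0,1)^n}\cH^k\big(G\cap(\Omega+t)\big)\,dt=|\Omega|\,\cH^k\big(G\cap[0,1)^n\big)\le p.
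\]
After a translation we may therefore assume that $\cH^k(G\cap\Omega)\le p$.

Choose a ball $B$ centered at the origin that contains $\overline\Omega$, and apply Lemma~\ref{L:sums} to the map $T$ of Proposition~\ref{P:key}. The resulting family restricts to a $p$-sweepout of $\Omega$. Each of its cycles is the sum of a chain supported in $G$ and at most $p$ remainders. Consequently,
\[
\omega_p^k(\Omega)\le p+pKn^{k/2}\le(K+1)\,n^{k/2}\,p=(K+1)A^k\,n^{\frac k2}\,|\Omega|^{\frac kn}\,p^{\frac{n-k}n}.
\]
This is~\eqref{main:ineq} with $C_k=(K+1)A^k$.

By Proposition~\ref{P:lower} and~\eqref{E:ball},
\[
\omega_p^k(B^n)\ge4^{-k}\gamma_k\,(2\pi e)^{-k/2}\,n^{\frac k2}\,|B^n|^{\frac kn}\,p^{\frac{n-k}n},
\]
which gives the reverse inequality for all balls. Letting $p\to\infty$ in both estimates and using~\eqref{E:Weyl} for $B^n$, we obtain~\eqref{main:Weyl}.
\end{proof}

\section{Balls, spheres and cubes}\label{S:Examples}

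Since~\eqref{main:ineq} holds for every $p$, it determines the whole volume spectrum of the standard examples, uniformly in the dimension. Below, $\asymp$ means that the ratio of the two sides is bounded above and below by positive constants depending only on $k$.

\begin{theorem}\label{T:examples}
For all $n>k$ and $p\ge1$,
\[
\omega_p^k(B^n)\asymp\omega_p^k(S^n)\asymp p^{\frac{n-k}n},
\qquad
\omega_p^k\big((0,1)^n\big)\asymp p\,\min\big\{1,\sqrt n\,p^{-1/n}\big\}^k.
\]
\end{theorem}

\begin{proof}
For the ball, combine Proposition~\ref{P:lower} with~\eqref{main:ineq} and~\eqref{E:ball}. The case of the sphere follows from~\eqref{E:doubling}.

For the cube, sums of $p$ parallel coordinate planes give $\omega_p^k\le p$ by Lemma~\ref{L:sums}, and~\eqref{main:ineq} gives the other upper bound. For the lower bound, let
\[
\rho=\tfrac14\min\big\{1,(|B^n|\,p)^{-1/n}\big\}.
\]
A maximal $2\rho$-separated subset of $[\frac14,\frac34]^n$ has at least $|B^n|^{-1}(4\rho)^{-n}\ge p$ points. The open balls of radius $\rho$ about them are disjoint and lie in the cube. Thus~\eqref{E:packing} yields $\omega_p^k\ge p\gamma_k\rho^k$, and~\eqref{E:ball} completes the proof.
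\end{proof}

For the cube, the spectrum therefore grows linearly until $p^{1/n}$ reaches the order $\sqrt n$, and follows the Weyl law up to constants from that point on. We do not know whether $a(n,k)/n^{k/2}$ converges as $n\to\infty$, even for $k=1$.

\end{document}
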